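\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\HH{\mathbb{H}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\fT{\mathfrak{T}}
\def\bsl{\backslash}
\def\tX{\widetilde X}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\nrd{\operatorname{nrd}}
\def\vol{\operatorname{vol}}
\def\Ind{\operatorname{Ind}}
\def\ess{\mathrm{ess}}
\def\d{\mathrm{d}}

\begin{document}

\title[The Fourier isospectral problem]{On the Fourier isospectral problem for manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Zelditch's problem of deciding when the Laplacians of two closed manifolds are intertwined by a unitary Fourier integral operator. For negatively curved surfaces and for locally symmetric spaces of rank one, we show that this happens exactly when there is a unitary transplantation. Outside the arithmetic case, it happens exactly for Sunada pairs. In particular, we show that the isospectral surfaces of Vign\'eras admit no such operator.
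\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two closed Riemannian manifolds are isospectral if some unitary operator intertwines their Laplacians. Such an operator is obtained by matching orthonormal bases of eigenfunctions, and it need not have any relation to the geometry. The operators which do respect the underlying classical mechanics are the Fourier integral operators. Zelditch \cite{Ze} called two manifolds Fourier isospectral if the intertwining operator can be chosen in this class, and he posed the problem of characterizing such pairs.

The known results are as follows. The pairs constructed by Sunada \cite{Su} are Fourier isospectral, because their eigenfunctions can be transplanted (see \cite{Be}, \cite{Ze}). In the other direction, Zelditch proved that Fourier isospectral surfaces of negative curvature have a common finite Riemannian cover. This necessary condition does not decide the case of the first known isospectral surfaces, which were obtained by Vign\'eras \cite{Vi} from maximal orders in quaternion algebras. Those surfaces are commensurable, but they are not Sunada pairs \cite{Ch}. A converse of Sunada's theorem was proved by Pesce \cite{Pe} for generic metrics invariant under a given finite group.

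Here we close the gap between Zelditch's sufficient condition and his necessary condition. We work with negatively curved surfaces and, in higher dimension, with pairs of which one member is locally symmetric. We show that every Fourier isospectral pair is accounted for by Sunada's construction, applied once in the non-arithmetic case and possibly several times in the arithmetic case. We then show that the surfaces of Vign\'eras are not accounted for in this way. To our knowledge, they are the first isospectral manifolds of negative curvature which are proved not to be Fourier isospectral.

The reason is of endoscopic nature. The conjugacy classes of maximal orders in a quaternion algebra $B$ are separated by quadratic idele class characters $\chi$. By the argument of Labesse and Langlands \cite{LL}, the spectrum can depend on $\chi$ only if the corresponding quadratic field embeds in~$B$. A transplantation, however, acts on all representations of the commensurator, whether automorphic or not, and for every $\chi$ there is a representation which detects it. Automorphic representations with a self-twist play a related role in the work of Bartel and Page \cite{BP} on Hecke operators between Vign\'eras orbifolds.

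We mention the limits of our results. The canonical relations which we allow are locally graphs, possibly with many sheets. In the arithmetic case, the criterion in terms of transplantations is exact, but its reformulation in terms of Sunada's construction is exact only after taking multiples and adding components. The restriction on the manifolds in dimension greater than two comes only from the use of marked length spectrum rigidity.

\subsection{Basic objects}\label{basic}

We always assume the following.

\begin{cond}\label{cond}
The manifolds $X_1$ and $X_2$ are closed, connected, of negative sectional curvature and of the same dimension $d\ge2$. Either $d=2$, or $X_1$ is locally symmetric.
\end{cond}

We write $X_i=\Gamma_i\bsl\tX_i$, where $\tX_i$ is the universal cover. We call $X_i$ \emph{arithmetic} if it is locally symmetric and $\Gamma_i$ is an arithmetic lattice. Let $\Delta_i\ge0$ be the Laplacian and $P_i=\sqrt{\Delta_i}$. An operator $U:L^2(X_1)\to L^2(X_2)$ is \emph{intertwining} if $\Delta_2U=U\Delta_1$ on smooth functions. We identify the unit tangent and cotangent bundles, denote them by $SX_i$, and write $\alpha_i$ for the contact form and $\phi_t$ for the geodesic flow.

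A \emph{finite correspondence} is a closed manifold $\Sigma$, not necessarily connected, together with covering maps $p_i:\Sigma\to SX_i$ such that
\begin{itemize}
\item $p_2^*\alpha_2=\kappa\,p_1^*\alpha_1$ for a positive function $\kappa$ on $\Sigma$, and
\item the multiple points of the immersion $(p_1,p_2)$ form a nowhere dense subset of $\Sigma$.
\end{itemize}
The cone $\{(r\,p_2(s),\,r\kappa(s)p_1(s))\mid s\in\Sigma,\ r>0\}$ is an immersed homogeneous canonical relation, and each of its local sheets is the graph of a canonical transformation. By a \emph{Fourier integral operator} we mean a finite sum of classical Fourier integral operators of order zero attached to sheets of one such relation, plus a smoothing operator. This includes every classical operator of order zero whose canonical relation is a closed embedded local canonical graph. We allow multiple points because they occur in Sunada's examples. The manifolds are \emph{Fourier isospectral} if there is a unitary intertwining Fourier integral operator.

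Let $\lambda:\tX_1\to\tX_2$ be an isometry such that $\Gamma_\lambda=\Gamma_1\cap\lambda^{-1}\Gamma_2\lambda$ has finite index in $\Gamma_1$. We set
\begin{equation}\label{hecke}
T_\lambda f(x)=\sum_{\mu\in\Gamma_2\lambda\Gamma_1/\Gamma_1}f(\mu^{-1}x)\qquad(f\in L^2(X_1)).
\end{equation}
A \emph{transplantation} is a finite linear combination of such operators. It is an intertwining Fourier integral operator (cf.\ Lemma~\ref{indep}).

If there is a nonzero transplantation, we may identify $\tX_1$ and $\tX_2$ with one space $\tX$ in such a way that $\Gamma_1$ and $\Gamma_2$ are commensurable. We then denote by $\Lambda$ their commensurator in the isometry group of~$\tX$. A \emph{lattice} will be a subgroup of $\Lambda$ commensurable with $\Gamma_1$. It may have torsion. Consider the $\Q$-vector space whose basis consists of the $\Lambda$-conjugacy classes $[\Gamma]$ of lattices. A \emph{Sunada relation} is an element $\sum_j a_j[\Gamma'_j]$ for which there is a lattice $\Gamma_0$ containing all $\Gamma'_j$ such that
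\begin{equation}\label{sunada}
\sum_j a_j\,\Ind_{\Gamma'_j}^{\Gamma_0}1=0
\end{equation}
as a virtual character. We call $X_1$, $X_2$ a \emph{Sunada pair} if, for a suitable identification of the universal covers, $\Gamma_1$ and $\Gamma_2$ lie in a lattice $\Gamma_0$ and induce the same permutation character of it. This is Sunada's condition for the finite group $\Gamma_0/N$ acting on $N\bsl\tX$, where $N\subset\Gamma_1\cap\Gamma_2$ is normal and of finite index in $\Gamma_0$. We call $X_1$ and $X_2$ \emph{Sunada equivalent} if $[\Gamma_1]-[\Gamma_2]$ is a sum of Sunada relations.

\subsection{Summary of results}

Our answer to Zelditch's problem is the following.

\begin{thm}\label{main}
Assume Condition \ref{cond}.
\begin{enumerate}
\item The manifolds $X_1$ and $X_2$ are Fourier isospectral if and only if there is a unitary transplantation $L^2(X_1)\to L^2(X_2)$.
\item If $X_1$ is not arithmetic, they are Fourier isospectral if and only if they form a Sunada pair.
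\item If $X_1$ is arithmetic and they are Fourier isospectral, then they are Sunada equivalent. Conversely, if they are Sunada equivalent, there are an integer $m\ge1$ and a closed orbifold $Y$, possibly disconnected, such that the disjoint unions $mX_1\sqcup Y$ and $mX_2\sqcup Y$ are related by a unitary matrix of transplantations.
\end{enumerate}
\end{thm}

Next, let $F$ be a totally real number field and $B$ a quaternion division algebra over $F$ which splits at exactly one real place. Then $B^\times/F^\times\subset\PGL(2,\R)$ acts on the hyperbolic plane~$\HH$. For a maximal order $\cO$, let $\Gamma(\cO)$ and $N(\cO)$ be the images in $B^\times/F^\times$ of its group $\cO^1$ of elements of reduced norm one and of its normalizer.

\begin{thm}\label{vig}
Let $\cO_1$ and $\cO_2$ be maximal orders of $B$ which are not conjugate. Let $\Gamma(\cO_i)\subset\Gamma_i\subset N(\cO_i)$ be torsion-free groups, and set $X_i=\Gamma_i\bsl\HH$.
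\begin{enumerate}
\item The surfaces $X_1$ and $X_2$ are not Sunada equivalent, and hence not Fourier isospectral.
\item If $\Gamma_i=\Gamma(\cO_i)$, then no intertwining Fourier integral operator $L^2(X_1)\to L^2(X_2)$ is bounded below on a subspace of finite codimension. In particular, every such operator has distance at least $1$ from every unitary operator.
\end{enumerate}
\end{thm}

The surfaces in (2) are isospectral as soon as $B$ is ramified at a finite place. We will obtain in Section~\ref{examples} an explicit pair of genus $29$, and also arbitrarily large families of isospectral surfaces no two of which are Fourier isospectral.

\section{Preliminaries}

\subsection{Fourier integral operators}\label{fio}

Let $U$ be a Fourier integral operator attached to $\Sigma$. The points of $\Sigma$ which are not multiple are called simple. They form a dense open set, and near the image of a simple point the image of $\Sigma$ consists of a single sheet. The principal symbol $\sigma$ of $U$ is a smooth section of a line bundle on $\Sigma$. The symplectic half-density and the unitary structure of the Maslov bundle give this bundle a Hermitian metric. We denote by $\|\ \|_\ess$ the operator norm modulo compact operators.

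We use the following standard facts (see \cite[Sections 25.2, 25.3 and 29.1]{Ho}).
\begin{itemize}
\item[(a)] The operator $U$ is bounded on $L^2$, and it is compact if $\sigma=0$.
\item[(b)] Let $Q_i$ be a pseudodifferential operator of order zero on $X_i$ with principal symbol $q_i$. If the product of their microsupports meets only one small sheet of $\Sigma$, then $\|Q_2UQ_1\|_\ess$ is the maximum of $|(q_2\circ p_2)\,\sigma\,(q_1\circ p_1)|$ on this sheet. If it meets no sheet, then $Q_2UQ_1$ is compact.
\item[(c)] The operator $e^{-itP_i}$ is an elliptic Fourier integral operator attached to the graph of $\phi_t$. The operator $e^{itP_i}Q_ie^{-itP_i}$ is pseudodifferential with principal symbol $q_i\circ\phi_t$.
\end{itemize}

The lift of the geodesic flow to a connected finite cover of $SX_i$ is a volume-preserving Anosov flow. Hence it has a dense orbit, and every continuous invariant function is constant.

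\subsection{Rigidity theorems}

We need two known results. The first is due to Otal \cite{Ot} and Croke \cite{Cr} for surfaces. In higher dimension it is due to Hamenst\"adt \cite{Ha}, who uses \cite{BCG}.

\begin{thm}\label{mls}
Assume Condition \ref{cond} and that $X_1$, $X_2$ are orientable. If an isomorphism $\theta:\Gamma_1\to\Gamma_2$ preserves translation lengths, then there is an isometry $\lambda:\tX_1\to\tX_2$ such that $\theta(\gamma)=\lambda\gamma\lambda^{-1}$ for all $\gamma\in\Gamma_1$.
\end{thm}

The second combines Eberlein's theorem \cite{Eb}, by which the isometry group of $\tX_1$ is discrete unless $\tX_1$ is symmetric, with the arithmeticity criterion of Margulis \cite[Chapter~IX]{Ma}.

\begin{thm}\label{comm}
If $X_1$ is not arithmetic, then $\Gamma_1$ has finite index in its commensurator~$\Lambda$.
\end{thm}

\subsection{Transplantations}\label{transp}

The operator $T_\lambda$ is the pull-back to $\Gamma_\lambda\bsl\tX_1$ followed by summation over the fibres of the covering $\Gamma_\lambda\bsl\tX_1\to X_2$ induced by~$\lambda$. It is intertwining, and its adjoint is $T_{\lambda^{-1}}$. Products of such operators are given by the usual multiplication of double cosets. For $t\in\R$ we set
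\[
W_{\lambda,t}=e^{-itP_2}T_\lambda=T_\lambda e^{-itP_1}.
\]
This operator is attached to $\Sigma_{\lambda,t}=\Gamma_\lambda\bsl S\tX_1$, with the maps $p_1$ and $p_2$ induced by $v\mapsto v$ and $v\mapsto\phi_t\lambda v$. Its symbol vanishes nowhere.

\begin{lem}\label{indep}
For finitely many distinct pairs $(\Gamma_2\lambda\Gamma_1,t)$, the disjoint union of the $\Sigma_{\lambda,t}$ is a finite correspondence. The corresponding operators $W_{\lambda,t}$ are linearly independent modulo compact operators.
\end{lem}

\begin{proof}
Fix one representative of each double coset. Suppose that the point of $\Sigma_{\lambda,t}$ represented by $v$ has the same image as a point of $\Sigma_{\lambda',t'}$. The latter is represented by $\gamma_1v$ with $\gamma_1\in\Gamma_1$, and $\phi_{t'}\lambda'\gamma_1v=\gamma_2\phi_t\lambda v$ with $\gamma_2\in\Gamma_2$. Thus
\[
\mu v=\phi_{t-t'}v,\qquad \mu=\lambda^{-1}\gamma_2^{-1}\lambda'\gamma_1 .
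\]
If $\mu=1$, then $t=t'$, $\lambda=\lambda'$ and $\gamma_1\in\Gamma_\lambda$, so the two points coincide. Let $\mu\ne1$. For $t=t'$, the solutions $v$ lie over the fixed set of $\mu$, which is a proper submanifold. For $t\neq t'$, they are tangent to the unique axis of $\mu$. Hence the multiple points, which form a closed set, are contained in countably many closed nowhere dense sets. The first assertion follows from Baire's theorem. The second follows by applying (b) at a simple point of each component.
\end{proof}

In particular, an identity between transplantations holds already for the corresponding linear combinations of double cosets. Suppose that $\Gamma_1$ and $\Gamma_2$ are commensurable, and let $V$ be any complex representation of $\Lambda$. The formula $T_\lambda w=\sum_\mu\mu w$, with $\mu$ as in \eqref{hecke}, defines a map $V^{\Gamma_1}\to V^{\Gamma_2}$. We conclude that
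\begin{equation}\label{iso}
\text{a unitary transplantation induces an isomorphism }V^{\Gamma_1}\to V^{\Gamma_2}.
\end{equation}

We also recall the transplantation in Sunada's construction (cf.\ \cite{Be}, \cite{Ze}). For a subgroup $\Gamma$ of finite index in a lattice $\Gamma_0$, the space $L^2(\Gamma\bsl\tX)$ is the space of $L^2$-sections of the flat unitary bundle over $\Gamma_0\bsl\tX$ with fibre $\C[\Gamma_0/\Gamma]$. Isomorphic unitary representations are unitarily isomorphic. Suppose that \eqref{sunada} has integer coefficients, and let $Y$ and $Y'$ be the disjoint unions of orbifolds given by its positive and negative parts. Then we get a unitary isomorphism of flat bundles, and hence a unitary operator $L^2(Y)\to L^2(Y')$. Its entries are linear combinations of the operators $T_\lambda$ with $\lambda\in\Gamma_0$.

\section{Intertwining operators}

In this section we determine all intertwining Fourier integral operators up to compact operators. The passage from such an operator to a conjugacy of flows, and from there to Theorem~\ref{mls}, follows the strategy of \cite{Ze}. The additional point is that the symbol can be determined as well.

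\subsection{The modulus of the symbol}

Let $Z_i$ be the vector field on $\Sigma$ obtained by lifting the generator of the geodesic flow through~$p_i$.

\begin{lem}\label{modulus}
Let $U$ be an intertwining Fourier integral operator with symbol $\sigma$. Then $|\sigma|$ is constant on each component of $\Sigma$. On each component where it is not zero, we have $Z_1=Z_2$.
\end{lem}

\begin{proof}
For $v_i\in SX_i$ we set
\[
m(v_1,v_2)=\inf\|Q_2UQ_1\|_\ess,
\]
where $Q_i$ runs over the pseudodifferential operators of order zero with $q_i(v_i)=1$. Composing $Q_i$ with a further cutoff of essential norm one does not increase the norm. Hence we may restrict to operators with small microsupport. By (b), the function $m$ vanishes outside the image of $\Sigma$, and $m(p_1(s),p_2(s))=|\sigma(s)|$ if $s$ is simple. Since $e^{itP_2}U=Ue^{itP_1}$, it follows from (c) that
\[
m(\phi_tv_1,\phi_tv_2)=m(v_1,v_2).
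\]

Let $s$ be simple and $\sigma(s)\ne0$. For small $t$, the point $(\phi_tp_1(s),\phi_tp_2(s))$ lies in the image of $\Sigma$, hence on the sheet through $s$. Therefore $Z_1=Z_2$ and $Z_1|\sigma|^2=0$ at~$s$. The derivative of $|\sigma|^2$ also vanishes at every zero of $\sigma$. By density of the simple points, $Z_1|\sigma|^2=0$ on all of $\Sigma$. Thus $|\sigma|$ is constant on each component. If this constant is not zero, then $Z_1=Z_2$ on a dense subset of the component, hence on all of it.
\end{proof}

\subsection{The canonical relation}

\begin{lem}\label{relation}
Let $\Sigma$ be a connected finite correspondence on which $Z_1=Z_2$. Then $\Sigma$, with its two covering maps, is isomorphic to some $\Sigma_{\lambda,t}$.
\end{lem}

\begin{proof}
Let $\widetilde\Sigma$ be the universal cover of $\Sigma$ and $\Pi$ its deck group. The maps $p_i$ lift to coverings $\tilde p_i:\widetilde\Sigma\to S\tX_i$ which commute with the flows. They are equivariant with respect to homomorphisms $\theta_i:\Pi\to\Gamma_i$. The image of $\theta_i$ has finite index. Its kernel is cyclic if $d=2$ and trivial otherwise. The fundamental group of a closed negatively curved manifold has no nontrivial abelian normal subgroup. Hence $\ker\theta_1=\ker\theta_2$, and we obtain an isomorphism $\theta:\theta_1(\Pi)\to\theta_2(\Pi)$.

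We claim that $\theta$ preserves translation lengths. Let $\gamma\in\theta_1(\Pi)$ have translation length $\ell>0$, and choose $s\in\widetilde\Sigma$ such that $\gamma\tilde p_1(s)=\phi_\ell\tilde p_1(s)$. Since $p_1$ is a finite covering, there are $n\ge1$ and $\pi\in\Pi$ with $\pi s=\phi_{n\ell}s$. As $\Gamma_1$ acts freely, $\theta_1(\pi)=\gamma^n$. Then $\theta(\gamma)^n=\theta_2(\pi)$ translates the geodesic through $\tilde p_2(s)$ by $n\ell$. This proves the claim.

We apply Theorem~\ref{mls} to orientable finite covers. It gives an isometry $\lambda:\tX_1\to\tX_2$ such that $\theta_2(\pi)=\lambda\theta_1(\pi)\lambda^{-1}$ for all $\pi$ in a subgroup $\Pi'$ of finite index in~$\Pi$. The distance between the base points of $\tilde p_2(s)$ and $\lambda\tilde p_1(s)$ is $\Pi'$-invariant, hence bounded. So the geodesics through these two vectors stay at bounded distance for all time. In negative curvature they must agree up to a shift of the parameter, that is,
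\[
\tilde p_2(s)=\phi_{t(s)}\lambda\tilde p_1(s).
\]
The function $t(s)$ is continuous and invariant under $\Pi'$ and under the flow. Hence it is a constant~$t$.

The last equation now shows that $\theta_2(\pi)=\lambda\theta_1(\pi)\lambda^{-1}$ for all $\pi\in\Pi$, so that $\theta_1(\Pi)\subset\Gamma_\lambda$. Therefore $\tilde p_1$ induces a covering $\Sigma\to\Sigma_{\lambda,t}$ through which $(p_1,p_2)$ factors. This covering has degree one, because $\Sigma$ has simple points.
\end{proof}

\subsection{The principal part}

\begin{prop}\label{principal}
Every intertwining Fourier integral operator is the sum of a compact operator and a finite linear combination of the operators $W_{\lambda,t}$.
\end{prop}

\begin{proof}
Consider a component of $\Sigma$ on which the symbol of $U$ does not vanish identically. By Lemmas \ref{modulus} and \ref{relation}, it is some $\Sigma_{\lambda,t}$. Choose $c\in\C$ such that the symbol of $U-cW_{\lambda,t}$ vanishes at one point of this component. This operator is again intertwining and attached to $\Sigma$. By Lemma~\ref{modulus}, its symbol vanishes on the whole component, while it is unchanged on the other components. After treating all components in this way, we apply~(a).
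\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $U$ be a unitary intertwining Fourier integral operator. By Proposition~\ref{principal}, we have
\[
U\equiv\sum_t T(t)\,e^{-itP_1}
\]
modulo compact operators, where the $T(t)$ are transplantations and only finitely many of them are nonzero. Hence
\[
1=U^*U\equiv\sum_r\Big(\sum_{t-t'=r}T(t')^*T(t)\Big)e^{-irP_1}.
\]
By Lemma~\ref{indep} for the pair $X_1$, $X_1$, the inner sum equals $1$ for $r=0$ and vanishes for $r\ne0$. Summing over $r$, we see that the transplantation $T=\sum_tT(t)$ satisfies $T^*T=1$. In the same way, $UU^*=1$ gives $TT^*=1$. The converse is clear from Lemma~\ref{indep}.
\end{proof}

\section{Sunada's construction}

\subsection{The non-arithmetic case}

\begin{proof}[Proof of Theorem \ref{main} (2)]
A Sunada pair has a unitary transplantation by Section~\ref{transp}. Conversely, suppose that there is a unitary transplantation. By Theorem~\ref{comm}, the group $\Lambda$ is a lattice. Choose a normal subgroup $N$ of finite index in $\Lambda$ which is contained in $\Gamma_1\cap\Gamma_2$, and apply \eqref{iso} to the left regular representation $V=\C[\Lambda/N]$. The isomorphism commutes with right translations. Hence the permutation representations $\C[\Gamma_1\bsl\Lambda]$ and $\C[\Gamma_2\bsl\Lambda]$ are isomorphic.
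\end{proof}

\subsection{A trace on the Hecke algebra}

From now on, $X_1$ is arithmetic. We will construct a trace with values in the space of lattices modulo Sunada relations. The construction is an elementary analogue of the description of the compact part of the cocenter of a $p$-adic Hecke algebra by compact open subgroups (cf.\ \cite{HN}, \cite{Sc}).

The lattices form a basis of neighbourhoods of $1$ for a group topology on $\Lambda$. It is Hausdorff because $\Gamma_1$ is residually finite. The completion $L$ is a totally disconnected locally compact group, in which the closure of a lattice is its profinite completion. The map $K\mapsto K\cap\Lambda$ is a bijection from compact open subgroups to lattices, and it preserves coset spaces and double coset spaces. The group $L$ is unimodular, since conjugate lattices have the same covolume. We fix a Haar measure and denote by $e_K$ the characteristic function of $K$ divided by $\vol(K)$.

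Let $L_c$ be the set of elements of $L$ which lie in a compact subgroup. Every compact subgroup lies in a compact open one, so $L_c$ is open. By a theorem of Willis \cite{Wi}, valid in every totally disconnected locally compact group, $L_c$ is also closed.

Let $\mathcal S$ be the complex vector space spanned by the classes $[\Gamma]$, modulo the span of the Sunada relations. We write $[K]$ for the image of $[K\cap\Lambda]$ in $\mathcal S$. Since $\Lambda$ is dense in $L$, we have $[gKg^{-1}]=[K]$ for all $g\in L$.

\begin{prop}\label{trace}
There is a linear map $\tau:C_c^\infty(L)\to\mathcal S$ such that
\[
\tau(f*f')=\tau(f'*f)\qquad\text{and}\qquad\tau(e_K)=[K]
\]
for all $f$, $f'\in C_c^\infty(L)$ and all compact open subgroups $K$.
\end{prop}

\begin{proof}
First let $f$ be supported in a compact open subgroup $K$. Choose an open normal subgroup $N$ of $K$ such that $f$ is constant on its cosets, and let $n=[K:N]$. For $x\in K$ we set
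\[
f^K(x)=\frac1{|(\Z/n\Z)^\times|}\sum_{k\in(\Z/n\Z)^\times}\int_Kf(yx^ky^{-1})\,\d y .
\]
This does not depend on the choice of $N$. It is a class function on $K/N$ which takes the same value on all generators of a cyclic subgroup. By Artin's induction theorem,
\[
f^K=\sum_jc_j\Ind_{K_j}^K1
\]
for some open subgroups $K_j\subset K$ and $c_j\in\C$. We set $\tau_K(f)=\sum_jc_j[K_j]$. This is well defined, because the complex linear relations among permutation characters are spanned by the rational ones, which are Sunada relations.

We have $e_K^K=1$, so that $\tau_K(e_K)=[K]$. If $K\subset K'$, then $f^{K'}=\Ind_K^{K'}f^K$. Hence $\tau_{K'}(f)=\tau_K(f)$ by transitivity of induction. It follows that $\tau_K(f)$ does not depend on the compact open subgroup $K$ containing the support of $f$, since two such subgroups can be compared with their intersection. We denote it by $\tau(f)$.

For general $f$, the product of $f$ with the characteristic function of $L_c$ is locally constant and compactly supported. We write it as a finite sum $\sum_jf_j$, where $f_j$ is supported in a compact open subgroup $K_j$, and set $\tau(f)=\sum_j\tau(f_j)$. To see that this is well defined, suppose that $\sum_jf_j=0$. Partition $\bigcup_jK_j$ into compact open sets $E$, each of which is contained in or disjoint from every $K_j$. The restrictions of all $f_j$ to a given $E$ are supported in one compact open subgroup and have sum zero. So their values under $\tau$ have sum zero. Summing over $E$ gives $\sum_j\tau(f_j)=0$.

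By construction, $\tau$ is invariant under conjugation by $L$. Put $h_y(x)=f'(y^{-1}x)$. Since $L$ is unimodular,
\[
f*f'(x)=\int_Lf(y)\,h_y(x)\,\d y,\qquad f'*f(x)=\int_Lf(y)\,h_y(yxy^{-1})\,\d y .
\]
As integrals with values in $C_c^\infty(L)$, both are finite sums. Therefore $\tau(f*f')=\tau(f'*f)$.
\end{proof}

\subsection{The arithmetic case}

\begin{proof}[Proof of Theorem \ref{main} (3)]
Let $K_i$ be the closure of $\Gamma_i$ in $L$. We associate to $T_\lambda$ the characteristic function of $K_2\lambda K_1$ divided by $\vol(K_1)$, and similarly in the opposite direction. Then composition corresponds to convolution, and the identity of $L^2(X_i)$ corresponds to $e_{K_i}$. Let $T$ be a unitary transplantation, and let $f$ and $f'$ correspond to $T$ and $T^*$. By Lemma~\ref{indep}, we have $f'*f=e_{K_1}$ and $f*f'=e_{K_2}$. Proposition~\ref{trace} gives $[K_1]=[K_2]$. Thus $[\Gamma_1]-[\Gamma_2]$ lies in the complex span of the Sunada relations, hence in their rational span.

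Conversely, suppose that $X_1$ and $X_2$ are Sunada equivalent. For some $m\ge1$, the element $m[\Gamma_1]-m[\Gamma_2]$ is a sum of Sunada relations with integer coefficients. Let $Y'$ and $Y$ be the disjoint unions of their positive and negative parts. Then $mX_1\sqcup Y$ is isometric to $mX_2\sqcup Y'$. By Section~\ref{transp}, the orbifolds $Y'$ and $Y$ are related by a unitary matrix of transplantations.
\end{proof}

\section{The surfaces of Vign\'eras}

\subsection{Setup}\label{setup}

We use the notation of Theorem~\ref{vig} and refer to \cite{Vo} for the arithmetic of quaternion algebras. The groups $\Gamma_1$ and $\Gamma_2$ are commensurable, and their commensurator in the full isometry group $\PGL(2,\R)$ is $\Lambda=B^\times/F^\times$ (see \cite{Bo}).

Let $\A$ be the adele ring of $F$. We denote finite adelic completions by a hat, and we write $\widehat N$ for the normalizer of $\widehat\cO_1$ in $\widehat B^\times$. By strong approximation, the reduced norm induces a bijection from the set $B^\times\bsl\widehat B^\times/\widehat N$ of conjugacy classes of maximal orders onto the finite elementary abelian $2$-group
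\[
\fT=\widehat F^\times/\nrd(B^\times)\nrd(\widehat N)=\A^\times/F^\times\nrd(B_\infty^\times)\nrd(\widehat N).
\]
A character $\chi=\prod_v\chi_v$ of $\fT$ is a quadratic idele class character. It is unramified at all finite places, and $\chi_v=1$ at every finite place where $B$ is ramified.

\subsection{The spectrum}

The following result is due to Vign\'eras \cite{Vi} (see also \cite{LV}). We include a proof by the method of \cite{LL}, since it shows why the characters of $\fT$ are invisible in the spectrum.

\begin{prop}\label{spectrum}
If $B$ is ramified at some finite place, then the spectrum of $\Gamma(\cO)\bsl\HH$ is the same for all maximal orders $\cO$.
\end{prop}

\begin{proof}
Let $G$ be the algebraic group $B^\times/F^\times$, and let $B^1$ be the kernel of the reduced norm. Take a smooth compactly supported point-pair invariant $k$ on $\HH$ and a point $x_0\in\HH$. Let $f$ be the function on $B^1(\A)$ given by $k(x_0,g_\infty x_0)$ times the characteristic function of $\widehat\cO_1^1$. We set
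\[
\Theta(g)=\sum_{\gamma\in B^1(F)}f(g^{-1}\gamma g)\qquad(g\in G(F)\bsl G(\A)).
\]
The fibres of the map $G(F)\bsl G(\A)\to\fT$ have equal volumes. The mean value of $\Theta$ on the fibre belonging to $\cO$ is twice the trace of $k$ on $L^2(\Gamma(\cO)\bsl\HH)$, divided by the area of this surface. The area does not depend on $\cO$, and these traces determine the spectrum. By Fourier inversion on $\fT$, it suffices to show that $\Theta$ is orthogonal to $\chi\circ\nrd$ for every character $\chi\ne1$ of $\fT$.

On unfolding the inner product, the conjugacy class of $\gamma$ contributes a multiple of
\[
\int_{G_\gamma(F)\bsl G_\gamma(\A)}\chi(\nrd g)\,\d g,
\]
where $G_\gamma$ is the centralizer. This integral vanishes for $\gamma=\pm1$. For any other $\gamma$, class field theory shows that it vanishes unless $\chi$ is the character of the quadratic extension $F(\gamma)/F$. But that character is nontrivial at each place where $B$ is ramified, whereas $\chi$ is trivial at each such finite place.
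\end{proof}

\subsection{A representation of the commensurator}\label{rep}

Since $\cO_1$ and $\cO_2$ are not conjugate, we can choose a character $\chi$ of $\fT$ which takes the value $-1$ on the class of $\cO_2$. Let $I$ be the set of finite places $v$ with $\chi_v\ne1$. The algebra $B$ splits at these places.

For a finite place $v$ where $B$ splits, let $\cT_v$ be the tree of maximal orders in $B_v$. It has valency $q_v+1$, where $q_v$ is the order of the residue field. Let $d_v$ be its distance function and $R_{v,n}$ the operator which sums a function over the sphere of radius $n$. We denote by $o_i$ the family of vertices given by the completions of $\cO_i$. Let $\cT$ be the set of families $x=(x_v)_{v\in I}$ of vertices which agree with $o_1$ at almost all places. We define the colour of $x\in\cT$ by
\[
c(x)=\prod_{v\in I}(-1)^{d_v(o_1,x)}.
\]
For $g\in\widehat B^\times$ we have $c(gx)=\chi(\nrd g)\,c(x)$. Hence
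\begin{equation}\label{colour}
c(\lambda x)=c(x)\quad(\lambda\in\Lambda),\qquad c(o_1)=1,\qquad c(o_2)=-1 .
\end{equation}
Let $V$ be the space of functions $\xi:\cT\to\C$ which vanish at all points of colour $-1$ and satisfy $R_{v,1}\xi=0$ for every $v\in I$. By \eqref{colour}, it is a representation of~$\Lambda$.

We set
\[
\omega_v(n)=\begin{cases}(-q_v)^{-n/2}&\text{if $n$ is even,}\\0&\text{if $n$ is odd.}\end{cases}
\]
A radial function $\omega$ on $\cT_v$ is killed by $R_{v,1}$ if and only if $\omega(1)=0$ and $\omega(n-1)+q_v\omega(n+1)=0$ for $n\ge1$. This means that $\omega=\omega(0)\,\omega_v$.

\begin{lem}\label{dim}
The space $V^\Gamma$ is finite-dimensional for every lattice $\Gamma$. Moreover, $\dim V^{\Gamma_1}=1$ and $\dim V^{\Gamma_2}=0$.
\end{lem}

\begin{proof}
By strong approximation, $\cO_i^1$ is dense in $\prod_{v\in I}\cO_{i,v}^1$. So its orbits in $\cT$ are the products of spheres with centre $o_i$. A function $\xi\in V$ fixed by $\Gamma(\cO_i)$ is therefore radial in each variable, and
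\[
\xi(x)=\xi(o_i)\prod_{v\in I}\omega_v(d_v(o_i,x)).
\]
For $i=2$ we get $\xi=0$, because $c(o_2)=-1$. For $i=1$ the product is a nonzero element of $V$, and it is fixed by $N(\cO_1)$. This proves the second assertion.

For the first, we may assume that $\Gamma\subset\Gamma(\cO_1)$. The closure of its preimage in $\prod_{v\in I}\cO^1_{1,v}$ has finite index, hence is open. Thus it contains a product of principal congruence subgroups with exponents $n_v$, almost all of which are zero. If $n_v\ge1$, the $v$-th factor acts transitively on the descendants, at any given distance, of a vertex at distance $n_v$ from $o_1$. If $n_v=0$, it acts transitively on each sphere. In both cases the equation $R_{v,1}\xi=0$ determines an invariant function of the $v$-th variable from its values on the ball of radius $n_v$. Hence an element of $V^\Gamma$ is determined by its values on a finite set.
\end{proof}

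\begin{proof}[Proof of Theorem \ref{vig} (1)]
The linear form $[\Gamma]\mapsto\dim V^\Gamma$ vanishes on Sunada relations. Indeed, given \eqref{sunada}, choose a normal subgroup $N$ of finite index in $\Gamma_0$ which lies in all $\Gamma'_j$. By Frobenius reciprocity, $\dim V^{\Gamma'_j}$ is the inner product of $\Ind_{\Gamma'_j}^{\Gamma_0}1$ with the character of the finite-dimensional representation $V^N$ of $\Gamma_0/N$. By Lemma~\ref{dim}, this linear form takes the value $1$ on $[\Gamma_1]-[\Gamma_2]$. So the surfaces are not Sunada equivalent, and Theorem~\ref{main}~(3) applies.
\end{proof}

\subsection{Approximate null vectors}

We now take $\Gamma_i=\Gamma(\cO_i)$. We will truncate the invariant function of Lemma~\ref{dim} and transfer it to the surface.

\begin{lem}\label{null}
Let $\lambda_1,\dots,\lambda_r\in\Lambda$ and $\varepsilon>0$. There is an infinite-dimensional subspace of $L^2(X_1)$ on which $\|T_{\lambda_j}f\|\le\varepsilon\|f\|$ for all~$j$.
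\end{lem}

\begin{proof}
Choose a finite set $S$ of finite places at which $B$ splits such that the orders $\cO_1$, $\cO_2$ and $\lambda_j\cO_1\lambda_j^{-1}$ have the same completions outside~$S$. Let $G_S\subset\Lambda$ be the image of the group of elements of reduced norm one which lie in $\cO_{1,v}$ for all finite $v\notin S$. It contains $\Gamma_1$ and $\Gamma_2$, and it is normalized by each $\lambda_j$. We let it act on $\prod_{v\in S}\cT_v$. The stabilizer of $o_i$ is $\Gamma_i$. By strong approximation, the orbit $G_So_1$ consists of all families at even distance from $o_1$ in each factor, and the orbits of $\Gamma_2$ are the products of spheres with centre~$o_2$.

Fix $x_0\in\HH$ with trivial stabilizer in the countable group $\Lambda$. Let $\xi$ be a finitely supported function on $G_So_1$, and let $\beta\in L^2(\HH)$ be supported in a small disc around $x_0$. With $(g\beta)(x)=\beta(g^{-1}x)$, the function
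\[
f=\sum_{g\in G_S}\xi(g^{-1}o_1)\,g\beta
\]
is $\Gamma_1$-invariant. Let $\lambda$ be one of the $\lambda_j$, and set
\[
n_v=d_v(o_2,\lambda o_1),\qquad R_\lambda=\prod_{v\in S}R_{v,n_v}.
\]
As $\mu$ runs through $\Gamma_2\lambda\Gamma_1/\Gamma_1$, the point $\mu o_1$ runs once through the product of the spheres of radii $n_v$ around $o_2$, and $\mu G_S=\lambda G_S$. Therefore
\[
T_\lambda f=\sum_{g\in\lambda G_S}(R_\lambda\xi)(g^{-1}o_2)\,g\beta .
\]
The map $\Gamma_1g\mapsto g^{-1}o_1$ is a bijection from $\Gamma_1\bsl G_S$ onto $G_So_1$, and the map $\Gamma_2g\mapsto g^{-1}o_2$ is injective on $\Gamma_2\bsl\lambda G_S$. Only finitely many cosets occur in either sum. If the disc is small enough in terms of $\xi$, the translates occurring in each sum are disjoint. Then
\begin{equation}\label{norms}
\|f\|=\|\xi\|_{\ell^2}\|\beta\|,\qquad\|T_\lambda f\|\le\|R_\lambda\xi\|_{\ell^2}\|\beta\| .
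\end{equation}

By \eqref{colour}, the number $n_v$ is odd for some $v\in S\cap I$. All operators $R_{v,n}$ are bounded on $\ell^2$. For odd $n$, the operator $R_{v,n}$ is a polynomial in $R_{v,1}$ without constant term. We take $\xi=\prod_{v\in S}\xi_v$, where $\xi_v(x)=\omega_v(d_v(o_1,x))$ on the ball of radius $2M$ and $\xi_v=0$ outside it. The function $R_{v,1}\xi_v$ equals $(-q_v)^{-M}$ on the sphere of radius $2M+1$ and vanishes elsewhere. Hence
\[
\|\xi_v\|^2=1+M\,\frac{q_v+1}{q_v},\qquad\|R_{v,1}\xi_v\|^2=q_v+1 .
\]
For large $M$ we obtain $\|R_{\lambda_j}\xi\|\le\varepsilon\|\xi\|$ for all $j$. The lemma follows from \eqref{norms} by letting $\beta$ vary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vig} (2)]
Let $U$ be an intertwining Fourier integral operator. By Proposition~\ref{principal}, we have $U=\sum_jc_jW_{\lambda_j,t_j}+U_0$ with $U_0$ compact. Note that $\|W_{\lambda,t}f\|=\|T_\lambda f\|$, and that $U_0$ has norm at most $\varepsilon$ on some subspace of finite codimension. By Lemma~\ref{null},
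\[
\|Uf\|\le\varepsilon\Big(1+\sum_j|c_j|\Big)\|f\|
\]
on an infinite-dimensional subspace. Since $\varepsilon>0$ is arbitrary, both assertions follow.
\end{proof}

\subsection{Examples}\label{examples}

Let $F$ be a real quadratic field other than $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt5)$, and let $p\ge5$ be a prime which is inert in $F$. Let $B$ be ramified exactly at $p$ and at one real place.

A nontrivial torsion element of $\Gamma(\cO)$ would give an embedding of $F(\sqrt{-1})$ or $F(\sqrt{-3})$ in $B$. This is impossible, because $p^2\equiv1\bmod12$, so that $p$ splits in both extensions of $F$. Hence $\Gamma(\cO)\bsl\HH$ is a closed orientable hyperbolic surface. By the volume formula, its genus $g$ satisfies
\[
2g-2=\zeta_F(-1)\,(p^2-1).
\]
Since the prime ideal $(p)$ is principal, $\fT$ maps onto $\mathrm{Cl}(F)/\mathrm{Cl}(F)^2$.

\begin{exa}
Let $F=\Q(\sqrt{10})$ and $p=7$. The class number is two, and $\zeta_F(-1)=7/6$. By Proposition~\ref{spectrum} and Theorem~\ref{vig}, we obtain two isospectral surfaces of genus $29$ which are not Fourier isospectral.
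\end{exa}

\begin{exa}
By genus theory, the $2$-rank $r$ of $\mathrm{Cl}(F)$ can be made arbitrarily large. We obtain at least $2^r$ commensurable isospectral surfaces, no two of which are Fourier isospectral or Sunada equivalent.
\end{exa}

\begin{thebibliography}{BCG}

\bibitem[BP]{BP} A. Bartel and A. Page, \emph{Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}, arXiv:2407.07240.

\bibitem[Be]{Be} P. B\'erard, \emph{Transplantation et isospectralit\'e I}, Math. Ann. \textbf{292} (1992), 547--559.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem[Bo]{Bo} A. Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{8} (1981), 1--33.

\bibitem[Ch]{Ch} S. Chen, \emph{Constructing isospectral but non-isometric Riemannian manifolds}, Canad. Math. Bull. \textbf{35} (1992), 303--310.

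\bibitem[Cr]{Cr} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.

\bibitem[Eb]{Eb} P. Eberlein, \emph{Isometry groups of simply connected manifolds of nonpositive curvature II}, Acta Math. \textbf{149} (1982), 41--69.

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. \textbf{9} (1999), 90--140.

\bibitem[HN]{HN} N. Higson and V. Nistor, \emph{Cyclic homology of totally disconnected groups acting on buildings}, J. Funct. Anal. \textbf{141} (1996), 466--495.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem[LL]{LL} J.-P. Labesse and R. P. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. \textbf{31} (1979), 726--785.

\bibitem[LV]{LV} B. Linowitz and J. Voight, \emph{Small isospectral and nonisometric orbifolds of dimension $2$ and $3$}, Math. Z. \textbf{281} (2015), 523--569.

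\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Ot]{Ot} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. \textbf{131} (1990), 151--162.

\bibitem[Pe]{Pe} H. Pesce, \emph{Une r\'eciproque g\'en\'erique du th\'eor\`eme de Sunada}, Compositio Math. \textbf{109} (1997), 357--365.

\bibitem[Sc]{Sc} P. Schneider, \emph{The cyclic homology of $p$-adic reductive groups}, J. Reine Angew. Math. \textbf{475} (1996), 39--54.

\bibitem[Su]{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985), 169--186.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. \textbf{112} (1980), 21--32.

\bibitem[Vo]{Vo} J. Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics 288, Springer, 2021.

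\bibitem[Wi]{Wi} G. Willis, \emph{Totally disconnected groups and proofs of conjectures of Hofmann and Mukherjea}, Bull. Austral. Math. Soc. \textbf{51} (1995), 489--494.

\bibitem[Ze]{Ze} S. Zelditch, \emph{Isospectrality in the FIO category}, J. Differential Geom. \textbf{35} (1992), 689--710.

\end{thebibliography}

\end{document}
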